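\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{rmkintro}{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
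\newcommand{\cV}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Integral coherent cohomology of Hilbert modular varieties in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime which splits completely in a totally real field $F$. We prove that the integral coherent cohomology of the Hilbert modular variety for $F$, localised at a maximal ideal with non-solvable Galois image, is a complex of free modules placed in the degrees predicted by the theory over $\mathbb{C}$. This holds in every weight, including weight two and partial weight one, and no ordinary projector is applied. When $p$ is only assumed unramified, we prove the same in an explicit range of weights, and we show that torsion appears when the asymptotic form of our inequality is reversed.
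\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d\geq 2$. Over the complex numbers, the cuspidal cohomology of the automorphic line bundle of weight $k=(k_\tau)$ on a Hilbert modular variety for $F$ obeys a rule of Borel--Weil--Bott type \cite{Ha}. It lives in the degrees between
\[
q^-(k)=\#\{\tau: k_\tau\leq 0\}\qquad\text{and}\qquad q^+(k)=\#\{\tau: k_\tau\leq 1\}.
\]
In particular it lives in a single degree if $k$ is \emph{regular}, that is, if no $k_\tau$ equals $1$. One would like to know whether this rule holds over the $p$-adic integers. In regular weight, this means that there is no torsion and that all classes modulo $p$ lift to characteristic zero. In partial weight one, it is the bound on cohomological degrees which the method of Calegari and Geraghty \cite{CG} takes as an input.

The vanishing theorems of Dimitrov \cite{Di} and of Lan and Suh \cite{LS} address this question when $p$ is larger than roughly $\sum_\tau|k_\tau-1|$. For a fixed $p$ they reach only finitely many weights of mixed sign. For positive weights, D.~Yang \cite{YD} determined the ample cone modulo $p$, and vanishing theorems of Kodaira type are proved in \cite{YD,YS}. The vanishing of $H^0$ is studied in \cite{DK,GK}.

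The theory of $p$-adic families needs unbounded weights of all signs at one fixed prime. Here the closest result is due to Grossi \cite{Gr}, who developed higher Hida theory for Hilbert modular varieties, following Pilloni and Boxer--Pilloni \cite{Pi,BP}. When $p\geq 5$ is totally split and no $k_\tau$ lies in $\{0,1,2\}$, her results give the rule for the \emph{ordinary} part of the non-Eisenstein cohomology.

In this paper we prove the rule at totally split primes for the whole cohomology and for every weight. We also explain what remains of it at the other unramified primes.

\subsection{Main results}
Let $p$ be an odd prime unramified in $F$, let $\F=\overline{\F}_p$ and let $W=W(\F)$. Let $\cX/W$ be a smooth toroidal compactification, with boundary $D$, of a Hilbert modular variety of sufficiently small level prime to $p$. Let $\omega^{(k,w)}$ be the automorphic line bundle of weight $(k,w)$, where $k_\tau\equiv w \bmod 2$. Finally let $\m$ be the maximal ideal of the Hecke algebra attached to an irreducible, totally odd representation $\bar\rho:G_F\to\GL_2(\F)$.

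\begin{thmintro}[Totally split primes, Theorem \ref{main}]
Assume that $p$ splits completely in $F$ and that $\bar\rho$ has non-solvable image. For every weight $(k,w)$, the complex
\[
\RG(\cX,\omega^{(k,w)}(-D))_\m\simeq \RG(\cX,\omega^{(k,w)})_\m
\]
is represented by a complex of finite free $W$-modules in degrees $[q^-(k),q^+(k)]$.
\end{thmintro}

The hypothesis on the image can be weakened to genericity (Definition \ref{defgeneric}). Irreducibility alone suffices if no $k_\tau$ equals $0$ or $2$, which by parity is automatic in partial weight one.

Thus in regular weight the localised cohomology is free and sits in one degree. For example, $\m$-primary cusp forms modulo $p^s$ lift to characteristic zero, in the same weight and level, as soon as all $k_\tau\geq 2$ (Corollary \ref{corlift}). Moreover, the complexes from which the families of \cite{Gr} are built are concentrated in one degree before any projector is applied (Corollary \ref{corhida}).

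For a general unramified $p$, write $\tau-j$ for the image of $\tau$ under the $(-j)$-th power of Frobenius, and $f_\tau$ for the residue degree of the prime above $p$ determined by $\tau$. Put
\begin{equation}\label{defJ}
J(k)=\Big\{\tau:\ -k_\tau>\sum_{j=1}^{f_\tau-1}p^{-j}|k_{\tau-j}|\Big\}.
\end{equation}
The next result involves no localisation.

\begin{thmintro}[Unramified primes, Theorem \ref{unram}]
For every weight $(k,w)$ we have
\[
H^i(\cX_\F,\omega^{(k,w)})=0\ \text{ for } i<\#J(k),\qquad H^i(\cX_\F,\omega^{(k,w)}(-D))=0\ \text{ for } i>d-\#J(2-k).
\]
\end{thmintro}

Hence the conclusion of the first theorem holds, for any irreducible $\bar\rho$, whenever
\begin{equation}\label{balanced}
|k_\tau-1|-1>\sum_{j=1}^{f_\tau-1}p^{-j}\big(|k_{\tau-j}-1|+1\big)\quad\text{for all $\tau$ with $k_\tau\neq 1$.}
\end{equation}
As a condition on the sizes of the $k_\tau$, this is asymptotically optimal (Proposition \ref{sharp}). In particular, among the unramified primes, the first theorem holds in all weights only for the totally split ones.

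\begin{rmkintro}[Cases not covered]
We do not treat ramified primes. When $p$ is not totally split, condition \eqref{balanced} leaves out the weights with an entry $0$ or $2$, as well as a strip of bounded width along the walls of the asymptotic region.
\end{rmkintro}

\subsection{Strategy}
Both theorems are proved by induction over the Goren--Oort strata of the special fibre.

For the second theorem we first treat the weights $Nk+c$ with $N$ large. This is a partial ampleness statement in the sense of \cite{To}. The induction hypothesis shows that, in the degrees concerned, all partial Hasse invariants eventually act bijectively. Certain functions on the open stratum then act as commuting operators on a finite-dimensional cohomology group, and a Koszul complex shows that they cannot have a common eigenvector. We descend to the weight $k$ by the method of Deligne and Illusie \cite{DI}.

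This argument does not see the places with $k_\tau=0$. Some global input is needed there, since the partial Hasse invariants themselves violate the rule. For $p$ split we take a minimal stratum on which the rule fails, and the lowest offending degree in non-positive weight. The key observation is that Frobenius acts bijectively in this degree: \emph{a minimal counterexample is automatically ordinary}. It therefore comes from the mod $p$ \'etale cohomology of the stratum. By work of Tian and Xiao \cite{TX}, the stratum lifts to a quaternionic Shimura variety. Minimality of the degree also excludes torsion in the relevant $A_{\mathrm{inf}}$-cohomology group, so the class survives on the generic fibre. This contradicts the vanishing theorem of Caraiani and Tamiozzo \cite{CT}. Fontaine--Laffaille theory is never used, which is why $p$ need not be large.

\subsection{Outline of the paper}
In \S\ref{secprelim} we fix notation. In \S\ref{sechecke} we collect what we need about Hecke operators and the Goren--Oort strata. The two vanishing theorems modulo $p$ are proved in \S\ref{secmodp}, and their integral consequences in \S\ref{secint}.

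\section{Preliminaries}\label{secprelim}

\subsection{Hilbert modular varieties and automorphic line bundles}
Let $C$ be a completed algebraic closure of $W[1/p]$, identified with $\mathbb{C}$, and let $\Sigma=\Hom(\Oo_F,W)$. For $\tau\in\Sigma$ and $j\in\Z$, we write $\tau+j$ for the composite of $\tau$ with the $j$-th power of Frobenius, and $\p_\tau\mid p$ for the prime determined by $\tau$. We denote by $(e_\tau)$ the standard basis of $\Z^\Sigma$ and put $\one=\sum_\tau e_\tau$.

Let $K=K^p\GL_2(\Oo_F\otimes\Z_p)\subset\GL_2(\widehat{\Oo}_F)$ be neat and sufficiently small in the sense of \cite[\S2.1]{Gr}. Let $\cY/W$ be the Hilbert modular variety of level $K$, and let $\cX$ be a smooth projective toroidal compactification whose boundary $D$ has simple normal crossings. Each connected component of $\cY$ is a component of a moduli scheme of polarised Hilbert--Blumenthal abelian varieties. Let $\cA$ be the universal abelian scheme. Its first de Rham cohomology is a sum of rank two bundles $\cH_\tau$ with Hodge lines $\omega_\tau\subset\cH_\tau$, and these extend canonically to $\cX$. For $k_\tau\equiv w\bmod 2$ we set
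\[
\omega^{(k,w)}=\bigotimes_\tau \omega_\tau^{k_\tau}\otimes(\wedge^2\cH_\tau)^{(w-k_\tau)/2}.
\]

We will mostly work on one connected component $\cY^\circ\subset\cX^\circ$, whose special fibres are denoted by $Y\subset X$. There the polarisation trivialises $\wedge^2\cH_\tau$, so $\omega^{(k,w)}$ restricts to $\omega^k=\bigotimes_\tau\omega_\tau^{k_\tau}$. The latter bundle makes sense for all $k\in\Z^\Sigma$. The Gauss--Manin connection on $\cH_\tau$ gives a map $\omega_\tau^2\to\Omega^1_X(\log D)$, and the sum of these maps is the Kodaira--Spencer isomorphism
\begin{equation}\label{KS}
\bigoplus_\tau\omega_\tau^2\simeq\Omega^1_X(\log D).
\end{equation}
In particular the canonical bundle of $X$ is $\omega^{2\cdot\one}(-D)$.

\subsection{Compactifications}
Let $\pi:X\to X^*$ be the map to the minimal compactification. We have $\pi_*\Oo_X=\Oo_{X^*}$, and $\omega^{\one}$ descends to an ample line bundle on $X^*$.

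\begin{prop}[Lan \cite{La}]\label{koecher}
Let $k\in\Z^\Sigma$.
\begin{itemize}
\item[(i)] $R^i\pi_*(\omega^k(-D))=0$ for $i>0$.
\item[(ii)] The restriction $H^i(X,\omega^k)\to H^i(Y,\omega^k)$ is bijective for $i\leq d-2$ and injective for $i=d-1$.
\end{itemize}
\end{prop}

\section{Hecke operators and Hasse invariants}\label{sechecke}

\subsection{Hecke operators}
Fix a finite set $S$ of finite places of $F$, containing those above $p$, outside which $K$ is maximal and $\bar\rho$ is unramified. Let $q_v$ be the norm of $v$. The algebra $\T=W[T_v,S_v^{\pm1}:v\notin S]$ acts on $\RG(\cX,\omega^{(k,w)})$ and on $\RG(\cX,\omega^{(k,w)}(-D))$, see \cite{ERX}. The ideal $\m$ is generated by $p$ and by lifts of $T_v-\tr\bar\rho(\Frob_v)$ and $q_vS_v-\det\bar\rho(\Frob_v)$.

The operators $T_v$ permute the connected components, so we also use
\[
t_v=\big[K\,\mathrm{diag}(\varpi_v,\varpi_v^{-1})\,K\big]=S_v^{-1}T_v^2-q_v-1 .
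\]
Let $\T'=\Z[t_v:v\notin S]$ and let $\n\subset\T'$ be the preimage of $\m$. The $t_v$ come from the action of $\SL_2(\A_F^{p,\infty})$ on the connected prime-to-$p$ tower above $\cY^\circ$, and the word \emph{equivariant} refers to this action. Each $t_v$ is a finite \'etale correspondence on $\cY^\circ$. It comes with a prime-to-$p$ quasi-isogeny between the two pullbacks of $\cA$, which respects the polarisations. So $\T'$ acts on the cohomology of any equivariant complex of sheaves on $Y$. It also acts on $H^i(X,\omega^k)$ and $H^i(X,\omega^k(-D))$, compatibly with restriction to $Y$. The double coset defining $t_v$ is stable under inversion, so $t_v$ is self-adjoint for Serre duality.

\begin{defi}\label{defgeneric}
We call $\bar\rho$ \emph{generic} if there is an odd prime $\ell$, totally split in $F$ and with no divisor in $S$, such that for every $v\mid\ell$ the ratio of the eigenvalues of $\bar\rho(\Frob_v)$ is not $\ell^{\pm1}$.
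\end{defi}

The condition at $v$ is equivalent to $t_v-\ell(\ell+1)\notin\n$, so it depends only on $\n$. If $\bar\rho$ has non-solvable image, then it is generic \cite[\S7.1]{CT}.

The following fact is well known, and is also used in \cite[\S4.2]{Gr}.

\begin{lemma}\label{boundary}
We have $\RG(D,\omega^{(k,w)})_\m=0$.
\end{lemma}

\begin{proof}
By Nakayama's lemma we may work over $\F$. Choose $N$ such that $K$ contains the principal congruence subgroup of level $N$. The commutator subgroup of the image of $\bar\rho$ contains an element of trace $\neq2$. Otherwise it would be a normal unipotent subgroup, hence trivial by irreducibility, and the image would be abelian. By the Chebotarev density theorem there is therefore a prime $v=(\alpha)\notin S$, with $\alpha$ totally positive and $\alpha\equiv1\bmod Np$, such that $T_v-2\notin\m$.

The completion of $\cX_\F$ along the fibre $D_c$ over a cusp $c$ is the quotient of a completed torus embedding by a group of units $U$. The boundary of this torus embedding has proper toric strata and contractible dual complex. So its structure sheaf has only the constants as cohomology. It follows that $\RG(D_c,\omega^{(k,w)})=\RG(U,L_c)$, where $L_c$ is the line of constant terms of $q$-expansions at $c$. Since $\alpha\equiv 1\bmod N$, the correspondence $T_v$ fixes $c$. It lifts $U$-equivariantly to the torus embedding, after refining the cone decomposition. On $q$-expansions it is given by the usual formula $a_\nu\mapsto a_{\alpha\nu}+q_va_{\nu/\alpha}$, the normalising factors being $1$ because $\alpha\equiv1\bmod p$. Thus $T_v$ acts by $1+q_v=2$ on $L_c$, and hence on $\RG(U,L_c)$.
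\end{proof}

Let $B$ be a quaternion algebra over $F$ which is split at all finite places prime to $p$ and at exactly $n\geq1$ real places. Let $B^1$ be its group of elements of reduced norm one. For a compact open subgroup $U_p\subset B^1(F\otimes\Q_p)$, put $U=(K^p\cap\SL_2(\A_F^{p,\infty}))U_p$ and $\Gamma_U=B^1(F)\cap U$. Let $\mathfrak{H}$ be the upper half plane.

\begin{thm}[\cite{CT,YZ}]\label{etale}
Assume that $\bar\rho$ is generic, and let $\mathbb{L}$ be the local system attached to a finite-dimensional smooth $\F$-representation of $U_p$. Then $H^i(\Gamma_U\backslash\mathfrak{H}^n,\mathbb{L})_\n=0$ for $i<n$.
\end{thm}

\begin{proof}
We use the result of \cite{CT} in the form given in \cite[Theorem 1.5]{YZ}. It concerns a Shimura variety for $B^\times$ of neat level which is hyperspecial at $\ell$. It says that the $\F$-cohomology of this variety, localised at a generic maximal ideal of the spherical Hecke algebra at $\ell$, vanishes in degrees $<n$.

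By the Hochschild--Serre spectral sequence we may shrink $U_p$ and assume $\mathbb{L}=\F$. Choose a neat level $K'$ for $B^\times$, hyperspecial at $\ell$, whose norm one subgroup is $U$. By Chevalley's theorem on units \cite{Ch}, we can impose a congruence condition prime to $\ell$ on the reduced norm so that $\mathrm{Nrd}(K')\cap\Oo_F^\times=(K'\cap\Oo_F^\times)^2$. Then $\Gamma_U\backslash\mathfrak{H}^n$ is a connected component of the Shimura variety of level $K'$. It is stable under the $t_v$ with $v\mid\ell$, and genericity is detected by these operators.
\end{proof}

\subsection{Partial Hasse invariants and their strata}
Verschiebung defines equivariant sections $h_\tau\in H^0(X,\omega^{\bh_\tau})$, where $\bh_\tau=pe_{\tau-1}-e_\tau$. For $T\subset\Sigma$, let $X_T$ be the common zero locus of the $h_\tau$ with $\tau\in T$. It is smooth and projective of dimension $d-\#T$, and it does not meet $D$ if $T\neq\emptyset$ \cite{GO}. For $\tau\notin T$ there is an equivariant exact sequence
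\begin{equation}\label{hasse}
0\to\omega^{k-\bh_\tau}|_{X_T}\xrightarrow{h_\tau}\omega^k|_{X_T}\to\omega^k|_{X_{T\cup\{\tau\}}}\to0 .
\end{equation}

On $X_{\{\tau\}}$ the line $\omega_\tau$ is the kernel of Verschiebung on $\cH_\tau$, so it is horizontal. By \eqref{KS}, the conormal bundle $\omega^{-\bh_\tau}$ of $X_{\{\tau\}}$ is therefore identified with $\omega_\tau^2$. This gives an equivariant trivialisation $b_\tau$ of $\omega^{\bb_\tau}$ on $X_{\{\tau\}}$, where $\bb_\tau=pe_{\tau-1}+e_\tau$ (compare \cite{ERX}). It also gives
\begin{equation}\label{KST}
\Omega^1_{X_T}\simeq\bigoplus_{\tau\notin T}\omega_\tau^2\qquad(T\neq\emptyset).
\end{equation}

\subsection{Lifts of the strata}
In this subsection $p$ is totally split, so that $\bh_\tau=(p-1)e_\tau$ and $\bb_\tau=(p+1)e_\tau$. Fix $T\subsetneq\Sigma$ and put $n=d-\#T$. Let $Z\to X_T$ be the $\mu_{p+1}^T$-torsor obtained by extracting $(p+1)$-th roots of the $b_\tau$ for $\tau\in T$. Then
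\begin{equation}\label{torsor}
H^i(Z,\omega^k)=\bigoplus_{j\in\{0,\dots,p\}^T}H^i(X_T,\omega^{k+j}).
\end{equation}
Let $Z^\circ$ be the preimage of $Y$ in $Z$. Thus $Z^\circ=Z$ unless $T=\emptyset$, in which case $Z=X$ and $Z^\circ=Y$. Let $B$ be the quaternion algebra ramified exactly at the real places $\tau\in T$ and at the primes $\p_\tau$ for $\tau\in T$. Fix a CM quadratic extension $E/F$ in which all primes above $p$ are inert.

\begin{prop}\label{lift}
There exist a smooth quasi-projective $W$-scheme $\cZ$ with special fibre $Z^\circ$, projective if $T\neq\emptyset$, and an abelian scheme $\cB/\cZ$ of dimension $2d$ with an action of $\Oo_E$, with the following properties.
\begin{itemize}
\item[(i)] The $t_v$ lift to commuting finite \'etale correspondences on $\cZ$, equipped with $\Oo_E$-linear prime-to-$p$ quasi-isogenies between the two pullbacks of $\cB$.
\item[(ii)] For $\tau\notin T$ there is an equivariant isomorphism $\cB[\p_\tau^\infty]\simeq\cA[\p_\tau^\infty]\otimes_{\Oo_F}\Oo_E$ over $Z^\circ$.
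\item[(iii)] $\cZ(\mathbb{C})$ is a disjoint union of quotients $\Gamma_U\backslash\mathfrak{H}^n$, on which $\cB[p]$ is the local system attached to a smooth representation of $U_p$. These identifications respect the $t_v$.
\end{itemize}
\end{prop}

\begin{proof}
If $T=\emptyset$, take $\cZ=\cY^\circ$ and $\cB=\cA\otimes_{\Oo_F}\Oo_E$.

Let $T\neq\emptyset$. The construction $\cA\mapsto\cA\otimes\Oo_E$ identifies the connected Hilbert tower with a connected tower of PEL Shimura varieties for a unitary group of signature $(1,1)$ at every real place. We apply \cite[Theorems 5.2 and 5.8]{TX}, together with Morita equivalence. As $p$ is totally split, no $\mathbb{P}^1$-factors occur. These theorems identify $X_T$, equivariantly, with the special fibre of a smooth projective scheme $\cS/W$. This scheme is a union of components of a second unitary PEL Shimura variety, of signature $(2,0)$ or $(0,2)$ at $T$ and with derived group $B^1$. Its universal abelian scheme $\cB$ is related to $\cA\otimes\Oo_E$ over $X_T$ by a quasi-isogeny which modifies only the $\p_\tau$-divisible groups with $\tau\in T$.

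The finite \'etale cover $Z\to X_T$ lifts uniquely, hence equivariantly, to a cover $\cZ\to\cS$. Properties (i) and (ii) follow. For (iii) we must check that $\cZ_C\to\cS_C$ is a congruence cover.

For $\tau\in T$, the signature condition makes $\cB[\p_\tau^\infty]$ the twist of a Lubin--Tate group by an \'etale local system. Hence the groups $\cB[\p_\tau]$, $\tau\in T$, become constant on a finite \'etale cover $\cS'\to\cS$, whose generic fibre is obtained by shrinking the level at these primes. On $\cS'_\F$ the $\p_\tau$-part of $H^1_{\dR}(\cB)$ is a trivial bundle. On each component of $\cS'_\F$, scale the quasi-isogeny of $\p_\tau$-divisible groups to an isogeny not divisible by $p$. It induces a non-zero map from this trivial bundle to $\cH_\tau^{\oplus2}$. So $\omega_\tau$ or $\omega_\tau^{-1}$ has a non-zero section. As $\omega_\tau$ is a torsion line bundle on a proper integral variety, it is trivial. Therefore the torsor $Z$ splits over $\cS'_\F$, and $\cZ$ splits over $\cS'$, as required. Finally, two lifts of the action of $\SL_2(\A_F^{p,\infty})$ to this torsor differ by a character, so they coincide. Thus the correspondences $t_v$ on $\cZ_C$ are the standard ones.
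\end{proof}

\section{Mod $p$ theory}\label{secmodp}

\subsection{Large weights}
In this subsection and the next, $p$ is only assumed to be unramified. Recall the set $J(k)$ from \eqref{defJ}.

\begin{lemma}\label{signs}
Let $T\subset\Sigma$. The vectors $\bh_\tau$ for $\tau\notin T$ and $\bb_\tau$ for $\tau\in T$ form a basis of $\Q^\Sigma$. Let $m_\tau(k)$ be the coordinates of $k$ in this basis. Then $m_{\tau+1}(k)<0$ for all $\tau\in J(k)$. In particular $m_\tau(\one)>0$ for all $\tau$.
\end{lemma}

\begin{proof}
The coordinates satisfy $k_\tau=pm_{\tau+1}-\varepsilon_\tau m_\tau$, where $\varepsilon_\tau=1$ for $\tau\notin T$ and $\varepsilon_\tau=-1$ for $\tau\in T$. Substituting these relations into each other $f=f_\tau$ times gives
\begin{equation}\label{coord}
(p\pm p^{1-f})\,m_{\tau+1}=k_\tau+\sum_{j=1}^{f-1}\varepsilon_\tau\cdots\varepsilon_{\tau-j+1}\,p^{-j}k_{\tau-j}.
\end{equation}
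This proves the first two assertions. The last one follows because $J(-\one)=\Sigma$.
\end{proof}

\begin{prop}\label{asymp}
Let $k,c\in\Z^\Sigma$ and $T\subset\Sigma$, and put $I=\{\tau+1:\tau\in J(k)\}$. If $i<\#(I\smallsetminus T)$, then $H^i(X_T,\omega^{Nk+c})=0$ for all large $N$.
\end{prop}

\begin{proof}
We fix $k$ and prove the statement for all $c$, by descending induction on $T$ and, for a given $T$, by induction on $i$. Put $n=d-\#T$, so that $0\leq i<n$, and put $V_N(c)=H^i(X_T,\omega^{Nk+c})$. All statements below hold for $N$ large in terms of $c$.

\emph{Step 1: for every $\tau\notin T$ and every $c$, the map $h_\tau:V_N(c-\bh_\tau)\to V_N(c)$ is bijective.} By \eqref{hasse} and the induction hypothesis for $T\cup\{\tau\}$, this map is injective, and it is bijective if $\tau\notin I$. Choose $N_0\geq1$ such that all $N_0m_\tau(k)$ are integers. By Lemma \ref{signs}, we can pass from the weight $Nk+c$ to the weight $(N+N_0)k+c$ by finitely many operations of two kinds:
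\begin{itemize}
\item adding or subtracting $\bb_\tau$ with $\tau\in T$, or $\bh_\tau$ with $\tau\notin T\cup I$;
\item subtracting $\bh_\tau$ with $\tau\in I\smallsetminus T$, each such $\tau$ being used at least once.
\end{itemize}
The first kind preserves the dimension of $H^i$, and the second does not increase it. So for $\tau\in I\smallsetminus T$ we have
\[
\dim V_{N+N_0}(c)\leq\dim V_N(c-\bh_\tau)\leq\dim V_N(c).
\]
In each residue class of $N$ modulo $N_0$, the sequence $\dim V_N(c)$ is eventually non-increasing, hence eventually constant. Both inequalities are then equalities, which proves the claim.

\emph{Step 2: a common eigenvector.} Since all $m_\tau(\one)$ are positive, there is an $a\geq1$ such that $\omega^{a\one}$ has a section $s_0$ on $X_T$ which is a monomial in the $h_\tau$ ($\tau\notin T$) and the $b_\tau$ ($\tau\in T$). This bundle descends to an ample bundle on $\pi(X_T)$. After replacing $s_0$ by a power, we can therefore choose sections $s_1,\dots,s_n$ of $\omega^{a\one}$ such that $s_0,\dots,s_n$ have no common zero.

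By Step 1, the maps $V_N(c)\xrightarrow{s_0}V_N(c+a\one)\xrightarrow{s_0}V_N(c+2a\one)$ are bijective. The endomorphisms $s_0^{-1}s_j$ of $V_N(c)$ commute, as one sees after composing with $s_0^2$. Suppose that $V_N(c)\neq0$. Then these endomorphisms have a common eigenvector. In other words, there are $\lambda_j\in\F$ such that the sections $u_j=s_j-\lambda_js_0$ define a map
\begin{equation}\label{noninj}
(u_1,\dots,u_n):V_N(c)\to V_N(c+a\one)^{\oplus n}
\end{equation}
which is not injective. The common zero locus $\Lambda$ of the $u_j$ in $\pi(X_T)$ is projective and is contained in the affine set $s_0\neq0$. So $\Lambda$ is finite.

\emph{Step 3: the Koszul complex.} Let $K^\bullet$ be the Koszul complex of $u_1,\dots,u_n$ on $X_T$, placed in degrees $[0,n]$, with $K^j=(\omega^{Nk+c+ja\one})^{\oplus\binom nj}$. We claim that $\mathbb{H}^j(X_T,K^\bullet)=0$ for $j<n$. By Serre duality, this group is dual to $\mathbb{H}^{n-j}$ of a Koszul complex in degrees $[-n,0]$ whose terms are sums of sheaves $\omega^{k'}(-D)|_{X_T}$. These terms are $\pi_*$-acyclic, by Proposition \ref{koecher}(i) if $T=\emptyset$ and trivially otherwise. The direct image of this complex lives in degrees $\leq0$ and is exact outside the finite set $\Lambda$. So it has no hypercohomology in positive degrees, and the claim follows.

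By the induction on $i$ we have $H^b(X_T,K^j)=0$ for all $j$ and all $b<i$, with a bound on $N$ independent of the $\lambda_j$. Hence the kernel of \eqref{noninj} equals $\mathbb{H}^i(X_T,K^\bullet)$, which is zero. This contradiction shows that $V_N(c)=0$.
\end{proof}

\subsection{Descent along Frobenius}
Let $\Fr$ denote the absolute Frobenius. Since the logarithmic cotangent bundle is a sum of line bundles, the theorem of Deligne and Illusie needs no assumption on the size of $p$. This observation is not new (see \cite{AS} for related refinements), but we recall the argument.

\begin{lemma}\label{DIlemma}
In the derived category of $\Oo_X$-modules, $\Fr_*\Omega_X^\bullet(\log D)\simeq\bigoplus_j\Omega_X^j(\log D)[-j]$.
\end{lemma}

\begin{proof}
The pair $(X,D)$ lifts to $W$. So \cite[\S2 and \S4.2]{DI} gives a morphism $\Omega^1_X(\log D)[-1]\to\Fr_*\Omega^\bullet_X(\log D)$ which induces the inverse Cartier isomorphism in degree one. Restrict it to each summand $\omega_\tau^2$ of \eqref{KS}, and fix an order on $\Sigma$. For each subset $P\subset\Sigma$, the ordered wedge product of the restrictions indexed by $P$ is a morphism $\bigotimes_{\tau\in P}\omega_\tau^2[-\#P]\to\Fr_*\Omega_X^\bullet(\log D)$. The inverse Cartier isomorphism is multiplicative, so the sum over all $P$ is a quasi-isomorphism.
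\end{proof}

\begin{thm}\label{unram}
For every $k\in\Z^\Sigma$ we have $H^i(X,\omega^k)=0$ for $i<\#J(k)$, and $H^i(X,\omega^k(-D))=0$ for $i>d-\#J(2-k)$.
\end{thm}

\begin{proof}
For a line bundle $L$, put $\delta^i(L)=\sum_{a+j=i}\dim H^a(X,\Omega^j_X(\log D)\otimes L)$. By Lemma \ref{DIlemma}, this is the dimension of $\mathbb{H}^i(X,L\otimes\Fr_*\Omega^\bullet_X(\log D))$. The terms of this complex are $\Fr_*(L^p\otimes\Omega^j_X(\log D))$, so $\delta^i(L)\leq\delta^i(L^p)$. Thus $\delta^i(\omega^k)\leq\delta^i(\omega^{p^sk})$ for all $s$. If $i<\#J(k)$, the right hand side vanishes for large $s$ by \eqref{KS} and Proposition \ref{asymp}. This proves the first assertion. The second follows by Serre duality.
\end{proof}

\subsection{The totally split case}
If $p$ is totally split, then $J(k)=\{\tau:k_\tau<0\}$. It remains to gain one more degree for each place with $k_\tau=0$. We first give a criterion for a mod $p$ \'etale class to survive on the generic fibre. The link between this question and torsion in prismatic cohomology was studied by Li and Liu \cite{LL}. Cohomology with coefficients in $\F$ always means \'etale cohomology.

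\begin{lemma}\label{special}
Let $\cP$ be a smooth quasi-projective $W$-scheme with a commuting family of finite \'etale correspondences. Let $M$ be a multiplicative set in the polynomial $\F$-algebra on this family. Assume that
\[
M^{-1}H^{j-1}_{\dR}(\cP_\F)=0\qquad\text{and}\qquad M^{-1}H^j(\cP_C,\F)=0 .
\]
Then the natural map $M^{-1}H^j(\cP,\F)\to M^{-1}H^j(\cP_\F,\Oo)$ is zero.
\end{lemma}

\begin{proof}
Let $\mathfrak{P}$ be the $p$-adic completion of $\cP_{\Oo_C}$. Its \'etale site is that of $\cP_\F$. Let $\nu$ be the projection to this site from the pro-\'etale site of the generic fibre of $\mathfrak{P}$. Let $\cK=A\Omega_{\mathfrak{P}}\otimes^L_{\Z}\F_p$, a complex of \'etale sheaves of $\Oo_C^\flat$-modules. By \cite[Theorem 14.1]{BMS} (see \cite{CK} for the \'etale topology), there are isomorphisms
\[
\cK/p^\flat\simeq\Omega^\bullet_{\cP_\F}\otimes_\F\Oo_C/p,\qquad \cK[1/p^\flat]\simeq(R\nu_*\widehat{\Oo}^{+\flat})[1/p^\flat].
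\]
They respect the unit $\F\to\cK$. They are also compatible with \'etale pullback, and hence with the correspondences.

The $p^\flat$-torsion in $H^j(\cK)$ is a quotient of $H^{j-1}(\cK/p^\flat)$. By the first assumption, $M^{-1}H^j(\cK)$ therefore injects into $M^{-1}H^j(\cK)[1/p^\flat]$. The map $\F\to\cK[1/p^\flat]$ factors through $R\nu_*\F$. So the map $H^j(\cP,\F)\to H^j(\cK)[1/p^\flat]$ factors through restriction to the generic fibre of $\mathfrak{P}$, and hence through $H^j(\cP_C,\F)$. By the second assumption, the map $M^{-1}H^j(\cP,\F)\to M^{-1}H^j(\cK)$ is zero. We conclude by composing with $\cK\to\cK/p^\flat\to\Oo_{\cP_\F}\otimes_\F\Oo_C/p$.
\end{proof}

For $T\subset\Sigma$ and $k\in\Z^\Sigma$, put $q_T(k)=\#\{\tau\notin T:k_\tau\leq0\}$.

\begin{thm}\label{split}
Assume that $p$ is totally split and that $\bar\rho$ is generic. For all $T\subset\Sigma$ and all $k\in\Z^\Sigma$, we have $H^i(X_T,\omega^k)_\n=0$ for $i<q_T(k)$.
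\end{thm}

\begin{proof}
All cohomology groups in this proof are localised at $\n$, and we omit this from the notation. We use descending induction on $T$, the case $T=\Sigma$ being empty. Put $n=d-\#T$, and suppose that the theorem holds for all larger sets but fails for $T$. We call $k$ \emph{non-positive} if $k_\tau\leq0$ for all $\tau\notin T$.

\emph{Step 1: the lowest degree.} Let $\tau\notin T$. By \eqref{hasse} and the induction hypothesis, the map
\begin{equation}\label{mult}
h_\tau:H^i(X_T,\omega^{k-(p-1)e_\tau})\to H^i(X_T,\omega^k)
\end{equation}
is injective for $i\leq q_{T\cup\{\tau\}}(k)$ and bijective for $i<q_{T\cup\{\tau\}}(k)$. If $k_\tau>0$, then $q_{T\cup\{\tau\}}(k)=q_T(k)$. So for $i<q_T(k)$ we may lower the positive entries of $k$ without changing $H^i$, until $k$ is non-positive.

Let $i_0$ be the least degree in which some non-positive weight has cohomology on $X_T$. We have just shown that $i_0\leq n-1$, and that $H^a(X_T,\omega^{k'})=0$ for every $k'$ and every $a<\min(i_0,q_T(k'))$. By \eqref{torsor}, and by Proposition \ref{koecher}(ii) when $T=\emptyset$, this gives
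\begin{equation}\label{low}
H^a(Z^\circ,\omega^{k'})=0\quad\text{for all $k'\in\Z^\Sigma$ and all } a<\min(i_0,q_T(k')).
\end{equation}

For non-positive $k$ we have $q_{T\cup\{\tau\}}(k)=n-1$, so \eqref{mult} is injective in degree $i_0$. Using this and \eqref{torsor}, we find a weight $k$ such that
\[
H^{i_0}(Z,\omega^k)\neq0,\qquad k_\tau=0\ \ (\tau\in T),\qquad r_\tau:=-k_\tau\in[0,p-2]\ \ (\tau\notin T).
\]
We fix this weight and put $L=\omega^k$.

\emph{Step 2: the classes of degree $i_0$ are ordinary.} Consider on $Z^\circ$ the de Rham complex $L^p\otimes\Omega^\bullet$ of $\Fr^*L$ with its canonical connection. Its cohomology sheaves are the $L\otimes\Omega^j$, and Frobenius factors as
\[
H^{i_0}(Z^\circ,L)\to\mathbb{H}^{i_0}(Z^\circ,L^p\otimes\Omega^\bullet)\to H^{i_0}(Z^\circ,L^p).
\]
By the conjugate spectral sequence, the kernel of the first map is filtered by subquotients of the groups $H^{i_0-1-j}(Z^\circ,L\otimes\Omega^j)$ with $j\geq1$. By the Hodge spectral sequence, the kernel of the second is filtered by subquotients of the groups $H^{i_0-j}(Z^\circ,L^p\otimes\Omega^j)$ with $j\geq1$. By \eqref{KS} and \eqref{KST}, both $L\otimes\Omega^j$ and $L^p\otimes\Omega^j$ are sums of bundles $\omega^{k'}$ with $q_T(k')\geq n-j>i_0-j$. So all these groups vanish by \eqref{low}.

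Hence Frobenius is injective on $H^{i_0}(Z^\circ,L)$, and therefore on its subspace $H^{i_0}(Z,L)$. Define
\[
\varphi:L\to L,\qquad \varphi(s)=s^p\prod_{\tau\notin T}h_\tau^{r_\tau}.
\]
By Step 1, multiplication by $\prod h_\tau^{r_\tau}$ is injective from $H^{i_0}(Z,L^p)$ to $H^{i_0}(Z,L)$. So $\varphi$ is an injective $p$-linear endomorphism of the non-zero finite-dimensional space $H^{i_0}(Z,L)$. It therefore has a fixed vector $x\neq0$.

The map $1-\varphi$ is a surjection of \'etale sheaves. So $x$ comes from $H^{i_0}(Z,\cF)$, where $\cF=\ker(1-\varphi)$. Let $\cF_\tau\subset\omega_\tau^{-1}$ be the sheaf of solutions of $s=h_\tau s^p$. It is lisse of rank one over $\F_p$ where $h_\tau\neq0$, and its other stalks are zero. A check on stalks gives $\cF=\bigotimes_\tau\cF_\tau^{\otimes r_\tau}$. Over $Z^\circ$, Artin--Schreier theory identifies the inclusion $\cF_\tau\subset\omega_\tau^{-1}$ with the $\tau$-part of $R^1g_*\F_p\subset R^1g_*\Oo$, where $g$ is the structure map of $\cA$.

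\emph{Step 3: de Rham cohomology below $i_0$.} Let $\cV=\bigotimes_{\tau\notin T}\cH_\tau^{\otimes r_\tau}$, with its Gauss--Manin connection. We claim that
\begin{equation}\label{dRvan}
H^{i_0-1}_{\dR}(Z^\circ,\cV)=0.
\end{equation}
The graded complex of $\cV\otimes\Omega^\bullet$ for the Hodge filtration is the tensor product, over $\tau\notin T$, of the two-term complexes
\[
\gr\cH_\tau^{\otimes r_\tau}\longrightarrow\gr\cH_\tau^{\otimes r_\tau}\otimes\omega_\tau^2 .
\]
The differential here is the lowering operator of $\mathfrak{sl}_2$ on the $r_\tau$-th tensor power of the standard representation. As $r_\tau<p$, this tensor power is a direct sum of representations $\mathrm{Sym}^j$ with $j<p$. On each of them the kernel of the lowering operator is the line of weight $-j\leq0$. So the kernel of the differential is a sum of non-positive powers of $\omega_\tau$, and its cokernel is a sum of powers of $\omega_\tau$. It follows that the $j$-th cohomology sheaf of the graded complex is a sum of bundles $\omega^{k'}$ with $q_T(k')\geq n-j$. Their $H^{i_0-1-j}$ vanishes by \eqref{low}, which proves \eqref{dRvan}.

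\emph{Step 4: a Kuga--Sato variety.} Take $\cZ$ and $\cB$ as in Proposition \ref{lift}. Let $r=\sum r_\tau$ and let $f:\cP=\cB^r\to\cZ$ be the $r$-fold fibre product. Label $r_\tau$ of the factors by $\tau$. We multiply the quasi-isogenies of Proposition \ref{lift}(i) by suitable integers congruent to $1$ modulo $p$, so that they become isogenies of degree prime to $p$. Then the $t_v$ lift to commuting finite \'etale correspondences on $\cP$.

We now construct a projector. For $u\in(\Oo_E/p)^\times$, choose a lift in $\Oo_E$. It defines an \'etale isogeny of any given factor of $\cP$, and these isogenies commute with each other and with the $t_v$. Consider $R^*f_*\F$ on $\cZ$, together with $R^*f_*\Oo$ and the relative de Rham cohomology on $Z^\circ$. Each is the exterior algebra on its part of degree one. On each of them the isogenies define an action of the group $((\Oo_E/p)^\times)^r$, whose order is prime to $p$.

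For each $\tau$ choose an embedding $\chi_\tau:\Oo_E/\p_\tau\to\F$, viewed as a character of $(\Oo_E/p)^\times$. In the degree one cohomology of $\cB$, only the characters $\chi_\tau$ and $\chi_\tau^p$ occur, each with multiplicity at most two. For $0\leq a,b\leq2$ and $p\geq3$, the congruence $a+pb\equiv1\bmod p^2-1$ forces $(a,b)=(1,0)$. So, within the exterior algebra of the $\p_\tau$-part, the $\chi_\tau$-eigenspace lies in degree one. To project onto this exterior algebra, we use the endomorphism $\epsilon_\tau$ of $\cB$ given by an element of $\Oo_F$ which is $1$ modulo $\p_\tau$ and $0$ modulo the other primes above $p$. Endomorphisms act by pullback on all the complexes in the proof of Lemma \ref{special}, compatibly with the maps used there. So that lemma also applies when the $\epsilon_\tau$ are added to the family.

Let $e$ be the product, over the factors of $\cP$, of $\epsilon_\tau^*$ and the idempotent of $\chi_\tau$, where $\tau$ is the label of the factor. On the three relative cohomologies, $e$ is a projector which kills every degree other than $r$. Put $\cG=eR^rf_*\F$. By Proposition \ref{lift}(ii) and proper base change, we have on $Z^\circ$
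\[
e\,\cH^r_{\dR}=\cV,\qquad eR^rf_*\Oo=L,\qquad \cG|_{Z^\circ}=\cF\otimes_{\F_p}\F,
\]
and the map $\cG|_{Z^\circ}\to L$ is induced by the inclusion $\cF\subset L$. Let $M$ be the multiplicative set generated by $e$ and $\T'\smallsetminus\n$. After inverting $M$, the Leray spectral sequences for $f$ have a single non-zero row. With $j=i_0+r$, we obtain
\[
M^{-1}H^{j-1}_{\dR}(\cP_\F)=H^{i_0-1}_{\dR}(Z^\circ,\cV),\qquad M^{-1}H^j(\cP_C,\F)=H^{i_0}(\cZ_C,\cG).
\]
The first group is zero by \eqref{dRvan}. The second is zero by Theorem \ref{etale} and Proposition \ref{lift}(iii), because $i_0<n$. Lemma \ref{special} now shows that the map
\begin{equation}\label{zero}
H^{i_0}(\cZ,\cG)\longrightarrow H^{i_0}(Z^\circ,L)
\end{equation}
is zero.

\emph{Step 5: the contradiction.} The restriction of $x$ to $Z^\circ$ is non-zero, by Proposition \ref{koecher}(ii) when $T=\emptyset$. We show that it lies in the image of \eqref{zero}. If $T\neq\emptyset$, then $\cZ$ is proper, so $H^{i_0}(\cZ,\cG)=H^{i_0}(Z,\cF\otimes\F)$. We conclude by Step 2.

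If $T=\emptyset$, let $G$ be the semi-abelian scheme over $\cX^\circ$ extending $\cA^\vee$. The \'etale sheaf $\underline{\Hom}(\mu_p,G[\p_\tau])$ on $\cX^\circ$ restricts on $\cY^\circ$ to the $\tau$-part of $R^1g_*\F_p$. By rigidity of groups of multiplicative type, its formation commutes with restriction to $X$, and this restriction is lisse on the ordinary locus. It agrees with $\cF_\tau$ on $Y$. As the boundary lies in the ordinary locus, it agrees with $\cF_\tau$ on all of $X$. Taking tensor products, we extend $\cG$ to a sheaf $\widetilde{\cG}$ on $\cX^\circ$ with $\widetilde{\cG}|_X=\cF\otimes\F$. By proper base change and Step 2, the class $x$ comes from $H^{i_0}(\cX^\circ,\widetilde{\cG})$. Restricting to $\cZ=\cY^\circ$ gives the contradiction.
\end{proof}

\section{Integral theory}\label{secint}

\subsection{Concentration}
We can now prove the main result.

\begin{thm}\label{main}
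Let $(k,w)$ be a weight and let $\bar\rho$ be irreducible. Assume one of the following.
\begin{itemize}
\item[(a)] $p$ is totally split in $F$ and $\bar\rho$ is generic.
\item[(b)] $k$ satisfies \eqref{balanced}. For $p$ totally split, this only means that no $k_\tau$ is $0$ or $2$.
\end{itemize}
Then $\RG(\cX,\omega^{(k,w)}(-D))_\m\simeq\RG(\cX,\omega^{(k,w)})_\m$ is represented by a complex of finite free $W$-modules in degrees $[q^-(k),q^+(k)]$.
\end{thm}

\begin{proof}
We claim that on each component $X$,
\[
H^i(X,\omega^k)_\n=0\ \text{ for }i<q^-(k),\qquad H^i(X,\omega^k(-D))_\n=0\ \text{ for }i>q^+(k).
\]
Note that $q^+(k)=d-q^-(2-k)$. In case (a), the claim follows from Theorem \ref{split} for $k$ and $2-k$, by Serre duality and the self-adjointness of the $t_v$. In case (b), condition \eqref{balanced} gives $J(k)=\{\tau:k_\tau\leq0\}$ and $J(2-k)=\{\tau:k_\tau\geq2\}$, and Theorem \ref{unram} applies.

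Now sum over the components and localise further at $\m$. By Lemma \ref{boundary} the two complexes in the statement agree. They are perfect over $W$, and their reduction modulo $p$ has cohomology only in degrees $[q^-(k),q^+(k)]$. A minimal free representative therefore lies in these degrees.
\end{proof}

For $s\geq1$, write $\cX_s=\cX\otimes W/p^s$.

\begin{cor}\label{corlift}
In the situation of Theorem \ref{main}, assume that $k$ is regular and put $q=q^-(k)$.
\begin{itemize}
\item[(i)] $H^i(\cX,\omega^{(k,w)})_\m$ is free for $i=q$ and zero otherwise, and its reduction modulo $p^s$ is $H^i(\cX_s,\omega^{(k,w)})_\m$.
\item[(ii)] $\T$ acts on these groups through its quotient acting on the holomorphic cusp forms of level $K$ and weight $((|k_\tau-1|+1)_\tau,w)$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) is immediate. By (i), part (ii) can be checked over $\mathbb{C}$. There the localised cohomology is cuspidal, and every cuspidal representation contributing to it contains a holomorphic form of the stated weight \cite{Ha}.
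\end{proof}

In these cases, then, the Galois representations attached in \cite{ERX} to classes modulo $p^s$ come from the Hecke algebra of classical forms of the expected weight and of level prime to $p$.

\subsection{Higher Hida theory before the projector}
Let $p$ be totally split. Let $D_{\tau,s}\subset\cX_s$ be the divisor of the canonical lift of $h_\tau^{p^{s-1}}$. Fix a regular weight $(k,w)$ and put $J=\{\tau:k_\tau\leq0\}$. For $a\in\Z_{\geq0}^\Sigma$, set
\[
C_s(a)=\RG\Big(\cX_s,\ \omega^{(k,w)}\big(\sum_{\tau\notin J}a_\tau D_{\tau,s}-\sum_{\tau\in J}a_\tau D_{\tau,s}\big)\Big)_\m .
\]
In \cite{Gr}, the $p$-adic cohomology of weight $(k,w)$ is formed from these complexes by taking the colimit over the $a_\tau$ with $\tau\notin J$ and the limit over the $a_\tau$ with $\tau\in J$. An ordinary projector is then applied.

\begin{cor}\label{corhida}
Assume that $\bar\rho$ is generic. Each $C_s(a)$ is a finite free $W/p^s$-module placed in degree $\#J$. The transition maps are split injections in the directions $\tau\notin J$ and surjections in the directions $\tau\in J$. In particular, the whole classical cohomology $C_s(0)$ is a subquotient of the $p$-adic cohomology modulo $p^s$.
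\end{cor}

\begin{proof}
Modulo $p$, the line bundle defining $C_s(a)$ restricts on each component to some $\omega^{k'}$ with $q^\pm(k')=\#J$, and it equals $\omega^{(k,w)}$ near $D$. So the proof of Theorem \ref{main} gives the first assertion. Modulo $p$, the cone of a transition map in the direction $\tau$ is filtered by the cohomology of such bundles restricted to $X_{\{\tau\}}$. By Theorem \ref{split} and Serre duality on $X_{\{\tau\}}$, this cohomology lies in degree $\#J$ if $\tau\notin J$ and in degree $\#J-1$ if $\tau\in J$. The transition map is thus injective modulo $p$ in the first case and surjective in the second. As the modules are free, this suffices.
\end{proof}

\subsection{Optimality}
Finally, we show that the inequality in \eqref{balanced} cannot be improved asymptotically. We use the familiar source of torsion given by multiplication by partial Hasse invariants, as in \cite{ERX}.

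\begin{prop}\label{sharp}
Let $a\in\Z_{>0}^\Sigma$, and assume that $a_\tau<\sum_{j=1}^{f_\tau-1}p^{-j}a_{\tau-j}$ for some $\tau$. Let $a'$ be obtained from $a$ by changing the sign of $a_\tau$. If $H^0(\cX,\omega^{(k,w)})_\m\neq0$, then $H^1(\cX,\omega^{(k+Na',w)})_\m$ has non-zero torsion for all sufficiently divisible $N$.
\end{prop}

\begin{proof}
Take $T=\emptyset$ in \eqref{coord}. The assumption gives $m_{\tau+1}(a')>0$. The relation $pm_{\tau'+1}=a'_{\tau'}+m_{\tau'}$ then shows that all coordinates of $a'$ in the Frobenius orbit of $\tau$ are positive. Those in the other orbits are positive by \eqref{coord}. So, for $N$ sufficiently divisible, a monomial in the partial Hasse invariants has weight $Na'$. Modulo $p$, a power of each $\wedge^2\cH_{\tau'}$ is trivial, compatibly with the Hecke action \cite{ERX}. After increasing $N$, this monomial is therefore a Hecke-invariant section of $\omega^{(Na',0)}$ on $\cX_\F$, and it is not a zero divisor. Multiplying by it shows that $H^0(\cX_\F,\omega^{(k+Na',w)})_\m\neq0$. For large $N$ the weight $k+Na'$ has a negative entry, so there are no non-zero forms of this weight in characteristic zero. The group just found is therefore the $p$-torsion of $H^1(\cX,\omega^{(k+Na',w)})_\m$.
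\end{proof}

Such a vector $a$ exists as soon as some $f_\tau\geq2$. Hence, if $p$ is unramified but not totally split, the conclusion of Theorem \ref{main} fails in infinitely many regular weights for every $\m$ which comes from a cusp form of level $K$.

\end{document}
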